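# The Barker–Larman conjecture fails in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct analytic, origin-symmetric convex bodies in $\mathbb R^n$, other than balls, whose sections by hyperplanes tangent to the unit sphere all have the same volume. Such bodies exist arbitrarily close to every concentric ball of radius greater than one. In the plane, where no such body exists, we construct two non-congruent smooth convex bodies whose chords tangent to the unit circle have equal lengths.

## 1. Introduction

Let $\mathbb B$ be the unit ball of $\mathbb R^n$, and let $K,L$ be convex bodies containing $\mathbb B$ in their interiors. Suppose that
$$\operatorname{vol}_{n-1}(K\cap H)=\operatorname{vol}_{n-1}(L\cap H)$$
for every hyperplane $H$ tangent to $\mathbb B$. Barker and Larman [BL, Conjecture 2] conjectured that $K=L$, even with an arbitrary convex body in place of $\mathbb B$.

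**Previous results.** Uniqueness is known in the following cases:

- $n=2$ and $L$ is a concentric disc (Santaló [Sa]);
- both bodies are polytopes (Yaskin [Y]);
- $n=3$, $L$ is a concentric ball, and the bodies have equal volume (Yaskin and Yaskina [YY]);
- $n=4$, $K$ is a symmetric body of revolution, and $L$ is a concentric ball whose radius lies in a certain set of positive Hausdorff dimension (Haddad and Ryabogin [HR]).

There are also positive results for sections of higher codimension [BL] and for two inner discs in the plane [YZ].

In the other direction, Haddad [H] found a formal power series of non-spherical bodies in $\mathbb R^4$ with constant sections, starting at $2\mathbb B$. Its truncations are approximate counterexamples. To our knowledge, no exact counterexample was known in any dimension.

**New results.**

**Theorem 1.** *Let $n\ge3$ and $R>1$. Arbitrarily close to $R\mathbb B$ in the $C^\infty$ topology there is a convex body $K\subset\mathbb R^n$, not a ball, whose sections by hyperplanes tangent to $\mathbb B$ all have the same volume. It is an origin-symmetric body of revolution with real-analytic boundary of positive curvature.*

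Each such $K$ has the same section volumes as a concentric ball. Hence, for a dense set of radii $R>1$, the ball $R\mathbb B$ is not determined by these volumes. By Santaló's theorem the restriction $n\ge3$ is necessary. The conjecture nevertheless fails in the plane too.

**Theorem 2.** *There are non-congruent origin-symmetric convex bodies $K,L\subset\mathbb R^2$, with $C^\infty$ boundaries of positive curvature and with $\mathbb B$ in their interiors, such that $K\cap H$ and $L\cap H$ have equal length for every line $H$ tangent to $\mathbb B$.*

**Method.** For Theorem 1 we extend Haddad's formal construction to all dimensions and to a dense set of radii. We neither prove nor use convergence of the series. Instead we correct a truncation by a Newton scheme of Moser–Zehnder type [Z].

The main point is Lemma 4. In suitable coordinates, the linearized section operator is a spherical mean plus an operator that smooths by one more order. A Neumann series then inverts it for suitably badly approximable parameters, a device used for wave equations by Bambusi and Paleari [BP].

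The proof of Theorem 2, in Section 7, is independent of the rest.

## 2. Gegenbauer polynomials and admissible angles

Fix $n\ge3$ and put $\nu=(n-2)/2$. We identify rotationally symmetric functions on $S^{n-1}$ with even $2\pi$-periodic functions of the polar angle. We write $\langle f\rangle$ for the average over the sphere and $\overline f$ for the average over $[0,2\pi]$.

Let $P_k^\mu$ be the Gegenbauer polynomial normalized by $P_k^\mu(1)=1$, and let $p_k^\mu(\theta)=P^\mu_k(\cos\theta)$. We omit the superscript when $\mu=\nu$, so the $p_k$ are the zonal harmonics. Besides elementary properties, we use the following classical facts for $\mu=\nu,\nu+1$; see [Sz] and [DLMF, Ch. 18].

**(G1)** With $b_j=(\mu)_j/j!\asymp(1+j)^{\mu-1}$, the function $p_k^\mu$ is a positive multiple of $\sum_{j=0}^kb_jb_{k-j}\cos(k-2j)\theta$.

**(G2)** (Darboux.) Uniformly on compact subsets of $(0,\pi)$,
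$$\sin^\mu\!\alpha\; p_k^\mu(\alpha)=\kappa_{k,\mu}\big[\cos((k+\mu)\alpha-\mu\pi/2)+O(1/k)\big],\qquad \kappa_{k,\mu}\asymp k^{-\mu}.$$
Since $P_k'=\frac{k(k+2\nu)}{2\nu+1}P_{k-1}^{\nu+1}$, it follows that, for large $k$, $|p_k'(\alpha)|\ge ck^{1-\nu}$ wherever $|\cos((k+\nu)\alpha-\nu\pi/2)|\le1/2$.

**(G3)** (Product formula.) Put
$$D=(\cos(\phi-\alpha)-\cos\theta)(\cos\theta-\cos(\phi+\alpha)),$$
$$M_\mu f(\theta)=c_\mu(\sin\theta\sin\alpha)^{1-2\mu}\int_{\{0<\phi<\pi,\ D>0\}}D^{\mu-1}f(\phi)\sin\phi\,d\phi,$$
where $c_\mu$ is chosen so that $M_\mu1=1$. Then $M_\mu p_k^\mu=p_k^\mu(\alpha)p_k^\mu$.

**(G4)** For $l=2m$ and $k\ge l$, Dougall's linearization formula [DLMF, 18.18.22] gives
$$r_k:=\frac{\langle p_lp_k^2\rangle}{\langle p_k^2\rangle}=\overline{p_l}\,\prod_{i=1}^m\frac{(k+\nu)^2-(\nu+i-1)^2}{(k+\nu)^2-i^2},\qquad \overline{p_l}>0.$$

For $\alpha_0\in(0,\pi/2)$ put $s_0=\cos\alpha_0$ and $Z=\{k\text{ even}:P_k(s_0)=0\}$. Call $\alpha_0$ **admissible** if $Z\ne\emptyset$ and, with $l=\min Z$,

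1. distinct elements of $Z$ differ by more than $l$;
2. $\sin k\alpha_0\neq0$ for $k=2,4,\dots,l$.

**Lemma 1.** *Admissible angles are dense in $(0,\pi/2)$.*

*Proof.* Suppose that $l=2m$, that $P_l(s_0)=0$, and that $s_0^2$ has degree $m$ over $\mathbb Q$. Then $l=\min Z$, and no nonzero odd rational polynomial of degree less than $l$ vanishes at $s_0$. Applied to $\sin k\alpha/\sin\alpha$, as a polynomial in $\cos\alpha$, this gives condition 2.

If $j<k$ lie in $Z$, the three-term recurrence gives $P_k(s_0)=V(s_0)P_{j+1}(s_0)$, where $V$ is an odd rational polynomial of degree $k-j-1$. Since $P_{j+1}(s_0)\ne0$, condition 1 follows.

The zeros of $P_l$ become dense as $l\to\infty$. It therefore suffices to show that $P_l$ is irreducible as a polynomial in $s^2$ for infinitely many even $l$. Up to constant factors, $P_l(s)$ equals each of the hypergeometric sums
$$\sum_{i=0}^m\binom mi(-s^2)^i\prod_{j=0}^{i-1}\frac{l+n-2+2j}{1+2j},\qquad \sum_{i=0}^m\binom mi(s^2-1)^i\prod_{j=0}^{i-1}\frac{l+n-2+2j}{n-1+2j}.$$
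If $n$ is odd, take $p=l+n-2$ prime. The coefficients of the first sum have $p$-adic valuations $0,1,\dots,1$. If $n$ is even, take $p=l+n-3$ prime. The coefficients of the second sum have valuations $0,\dots,0,-1$. Eisenstein's criterion applies in both cases. ∎

For example, $s_0=1/\sqrt n$ gives an admissible angle with $l=2$. For $n=4$ this is Haddad's starting point.

Fix an admissible $\alpha_0$. Unless stated otherwise, constants in Sections 2–6 depend only on $n$ and $\alpha_0$.

**Lemma 2.** *There is $f_1\in\operatorname{span}(1,p_l)$, nonconstant, such that $\overline{f_1}=-\sin\alpha_0$ and, for $k\in Z$ and $j\in Z\setminus\{k\}$,*
$$\langle f_1^2p_k\rangle=0,\qquad \langle f_1p_jp_k\rangle=0,\qquad |\langle f_1p_k^2\rangle|\ge c\langle p_k^2\rangle .$$

*Proof.* By (G4), $r_k>0$ and $r_k\to\overline{p_l}$. If $\nu\ge1$, the sequence is nondecreasing. If $\nu=1/2$, it is decreasing, and replacing $(i-\frac12)^2$ by $(i-1)^2$ makes the product telescope, giving $r_l<\frac43\overline{p_l}$. In all cases $r_k\ge\frac34r_l$ and $\overline{p_l}\ge\frac34r_l$.

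Let $f_1$ be the multiple of $p_l-r_l/2$ with the required mean. The inequality follows. The first identity holds for $k=l$ because $\langle p_l^3\rangle=r_l\langle p_l^2\rangle$. The remaining identities follow from orthogonality and condition 1. ∎

## 3. An approximate solution

Describe a body of revolution by its *gauge* $h$, the reciprocal of its radial function, with $0<h<1$. Let $A_h(\xi)$ be the volume of its section by $\{z:z\cdot\xi=1\}$. For smooth families of smooth convex bodies, $A_h$ is smooth in $\xi$ and in the parameters, by transversality.

Central projection gives
$$A_h(\xi)=\int_{\{\omega\in S^{n-1}:\ \omega\cdot\xi\ge h(\omega)\}}(\omega\cdot\xi)^{-n}\,d\omega .$$
By Fubini's theorem and the Funk–Hecke formula,
$$\langle A_hp_k\rangle=\langle\Phi_k(h)p_k\rangle,\qquad \Phi_k(s)=|S^{n-2}|\int_s^1r^{-n}(1-r^2)^{\nu-1/2}P_k(r)\,dr. \tag{1}$$
For even $k$ we have $\Phi_k'(s_0)=0$ exactly when $k\in Z$, and then $\Phi_k''(s_0)\ne0$.

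We use the following coordinates. Let $\alpha$ be near $\alpha_0$, and let $u$ be a small, odd, $\pi$-periodic function. Write $f_\pm(\phi)=f(\phi\pm\alpha)$, and put
$$\Delta f=\tfrac12(f_+-f_-),\qquad \Sigma f=\tfrac12(f_++f_-),$$
$$X=\mathrm{id}+u,\qquad t=\mathrm{id}+\Sigma u,\qquad \psi=\alpha+\Delta u.$$
Thus $t\pm\psi=X_\pm$ and $\Delta\sin k\phi=\sin k\alpha\cos k\phi$.

Define the origin-symmetric convex body $K(u,\alpha)$ by
$$h\circ t=\cos\psi. \tag{2}$$
Its meridian is traced by the intersection of the tangents to the unit circle at angles $X(\phi-\alpha)$ and $X(\phi+\alpha)$. Our aim is to make
$$F(u,\alpha):=A_h\circ X$$
constant.

**Lemma 3.** *There are odd $\pi$-periodic trigonometric polynomials $u_1,\dots,u_6$ and a polynomial $\lambda(\varepsilon)$ with the following property. For $u^\varepsilon=\sum\varepsilon^ju_j$, the gauge $h_\varepsilon$ of $K(u^\varepsilon,\alpha_0+\varepsilon)$ satisfies*
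$$h_\varepsilon=s_0+\varepsilon f_1+O(\varepsilon^2),\qquad A_{h_\varepsilon}=\lambda(\varepsilon)+O(\varepsilon^7).$$

*Proof.* We first find a formal series $h=s_0+\sum_{j\ge1}\varepsilon^jf_j$ of even $\pi$-periodic trigonometric polynomials such that $\langle\Phi_k(h)p_k\rangle=0$ for all even $k\ge2$.

The equations of order one hold because $l\in Z$. Those of order two are
$$\Phi_k'(s_0)\langle f_2p_k\rangle+\tfrac12\Phi_k''(s_0)\langle f_1^2p_k\rangle=0,$$
and they are solvable by Lemma 2. At order $j\ge3$ we must solve
$$\Phi_k'(s_0)\langle f_jp_k\rangle+\Phi_k''(s_0)\langle f_1f_{j-1}p_k\rangle=c_{jk},$$
where $c_{jk}$ depends only on $f_1,\dots,f_{j-2}$ and vanishes for large $k$. By Lemma 2, the equations with $k\in Z$ can be met by adding to $f_{j-1}$ a finite combination of the $p_k$, $k\in Z$. This does not affect lower orders. The other equations are met by choosing $f_j$.

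Next we solve (2) formally, with $u=\sum_{j\ge1}\varepsilon^ju_j$ and $\alpha=\sum_{j\ge0}\varepsilon^j\alpha_j$. Write $\Psi=\arccos h=\alpha_0+\varepsilon\Psi_1+\cdots$, so that $\Psi_1=-f_1/\sin\alpha_0$ has mean one and degree $l$. The equation is
$$\alpha+\Delta u=\Psi\circ(\mathrm{id}+\Sigma u).$$
At order one it is solvable by condition 2, with $\alpha_1=1$. At order $j\ge2$ it reads
$$\alpha_j+\Delta u_j+(\partial_\alpha\Delta-\Psi_1'\Sigma)u_{j-1}=g_j.$$
Here the operators are taken at $\alpha_0$, and $g_j$ is an even $\pi$-periodic trigonometric polynomial determined by $u_1,\dots,u_{j-2}$ and $\alpha_1,\dots,\alpha_{j-1}$.

Call an even $k>0$ *exceptional* if $\sin k\alpha_0=0$. Such $k$ are the multiples of an integer greater than $l$, if any exist. For exceptional $k$,
$$(\partial_\alpha\Delta-\Psi_1'\Sigma)\sin k\phi=\pm(k\cos k\phi-\Psi_1'\sin k\phi),$$
and $\Psi_1'\sin k\phi$ contains no exceptional frequency. So we can match the exceptional frequencies by adding exceptional sines to $u_{j-1}$, again without affecting lower orders. We match the others by choosing $\alpha_j$ and $u_j$.

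Finally, take $\alpha-\alpha_0$ as the new parameter $\varepsilon$ and truncate $u$. By (2), the Taylor series of $h_\varepsilon$ agrees with the formal solution through order six. By (1), the Taylor coefficients of $A_{h_\varepsilon}$ through order six are orthogonal to every $p_k$ with $k\geq1$. Hence they are constants. ∎

## 4. The linearized section operator

For $2\pi$-periodic functions put
$$\|f\|_\sigma=\sum_k|\hat f_k|e^{\sigma|k|},\qquad \|f\|_\sigma^+=\sum_k(1+|k|)^{\nu+1}|\hat f_k|e^{\sigma|k|}.$$
Let $\mathcal A_\sigma$ and $\mathcal A_\sigma^+$ be the corresponding Banach algebras of even functions. Let $\mathcal U_\sigma$ be the space of odd $\pi$-periodic functions, holomorphic in $|\operatorname{Im}\theta|<\sigma$, with finite norm
$$|u|_\sigma=\max_{j\le n+7}\ \sup_{|\operatorname{Im}\theta|<\sigma}|u^{(j)}(\theta)|.$$

By (G1), a multiple $q_k^\mu$ of $p_k^\mu$ has the form
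$$q_k^\mu=\cos k\theta+\sum_{1\le j\le k/2}O\big((1+j)^\mu\big)\cos(k-2j)\theta.$$
Fix $\sigma_0$ so large that, for $\sigma\ge\sigma_0$ and $\mu=\nu,\nu+1$, the map $\cos k\theta\mapsto q_k^\mu$ is within $1/2$ of the identity on $\mathcal A_\sigma$ and on $\mathcal A_\sigma^+$. Both norms are then equivalent, uniformly in $\sigma$, to the same weighted $\ell^1$ norms of the coefficients in the basis $(q_k^\mu)$.

By (G2) and (G3), the operators $M=M_\nu:\mathcal A_\sigma\to\mathcal A_\sigma$ and $M_{\nu+1}:\mathcal A_\sigma\to\mathcal A^+_\sigma$ are uniformly bounded.

We also apply $M_\mu$ to kernels $\Theta(\theta,\phi)$, even in each variable, by integrating in $\phi$ as in (G3). Suppose that $\Theta$ is holomorphic on the product of two strips of half-width $\sigma$, with bounded derivatives through order $n+4$. Its cosine coefficients satisfy
$$|\Theta_{ij}|\le Ce^{-\sigma(i+j)}(1+i)^{-n-2}(1+j)^{-2}\|\Theta\|_{C^{n+4}}.$$
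Since $M_\mu[\Theta w]=\sum\Theta_{ij}\cos i\theta\;M_\mu[w\cos j\phi]$, we obtain
$$\|M_{\nu+1}[\Theta w]\|_\sigma^+\le C\|\Theta\|_{C^{n+4}}\|w\|_\sigma. \tag{3}$$

Let $\mathcal T_h$ denote the derivative of $h\mapsto A_h$.

**Lemma 4.** *There is $c_0>0$ such that the following holds for $\sigma\in[\sigma_0,\sigma_0+3]$, $\alpha$ near $\alpha_0$, and $|u|_\sigma<c_0$.*

**(a)** *The map $u\mapsto F(u,\alpha)$ extends from real $u$ to a uniformly bounded holomorphic map into $\mathcal A_\sigma$.*

**(b)** *For real $u$, define*
$$\mathcal L_uw=(\mathcal T_hv)\circ X,\qquad\text{where}\quad v\circ t=-\sin\psi\,\frac{X_+'X_-'}{t'}\,w. \tag{4}$$
*Then $\mathcal L_uw=a\,(M+\mathcal R)(bw)$, where the functions $a^{\pm1},b^{\pm1}\in\mathcal A_\sigma$ and the operator $\mathcal R:\mathcal A_\sigma\to\mathcal A_\sigma^+$ extend holomorphically in $u$ with uniform bounds. At $u=0$, $a$ and $b$ are constants and $\mathcal R=0$. The functions $F,a,b$ are $\pi$-periodic, and $M,\mathcal R$ preserve $\pi$-periodicity.*

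**(c)** *The derivative of $F$ in the direction $(X'\zeta,\dot\alpha)$ is $\zeta\,\partial_\theta F+\mathcal L_u(\Delta\zeta+\dot\alpha)$.*

*Proof.* Write $\cos X(\theta)=g(\cos\theta)$. The function $g$ is odd and holomorphic on the ellipse $\Omega=\{\cos\theta:|\operatorname{Im}\theta|<\sigma\}$. Near the boundary of the strip, $\sin\theta$ is bounded away from zero. So the chain rule and the maximum principle give $\|g-\mathrm{id}\|_{C^{n+7}(\Omega)}\le C|u|_\sigma$. For the same reason, dividing an odd periodic function by $\sin\theta$ preserves bounds on its derivatives.

Square brackets after a function will denote divided differences. Since $\Omega$ is convex, these are integrals of derivatives, and each order costs one derivative.

*The formula for $F$.* Let $u$ be real, and write the body as $\{(\tau,z):|z|\le f(\tau)\}$. Slicing the section into $(n-2)$-dimensional balls gives, for $0<x<\pi$,
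$$A_h(x)=\omega_{n-2}\sin^{-2\nu-1}\!x\int\big(f(\tau)^2\sin^2x-(1-\tau\cos x)^2\big)_+^\nu\,d\tau, \tag{5}$$
where $\omega_{n-2}$ is the volume of the unit ball of $\mathbb R^{n-2}$.

Substitute $\tau=\rho\cos t$, $f=\rho\sin t$, $\rho=1/\cos\psi$ and $x=X(\theta)$. Put $y=\cos\theta$ and $y_\pm=\cos(\phi\pm\alpha)$. The expression in parentheses becomes
$$\rho^2(\cos(t-\psi)-\cos x)(\cos x-\cos(t+\psi))=\rho^2DG,\qquad G=g[y,y_+]\,g[y,y_-].$$
With $J=\sin\alpha\sin\theta/\sin X(\theta)$ and a dimensional constant $c$, we get
$$F=c\,J^{2\nu+1}M_{\nu+1}\Big[G^\nu\rho^{2\nu}\frac{-\tau'(\phi)}{\sin\phi}\Big]. \tag{6}$$
The kernel is even in each variable, and $G=1+O(|u|_\sigma)$. So (3) proves (a).

*The linearization.* For the variation $v$ in (4), computing the swept area in two ways gives
$$\dot f\,|d\tau|=\rho\dot\rho\,dt=\rho^3\sin\psi\,X_+'X_-'w\,d\phi.$$
Unless the hyperplane contains a pole of the body, the expression in parentheses in (5) has simple zeros at the ends of the interval where it is positive. So we may differentiate under the integral, also when $\nu=1/2$. This gives
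$$\mathcal L_uw=c'J^{2\nu-1}M\Big[G^{\nu-1}\rho^n\sin\psi\,\frac{\sin t}{\sin\phi}X_+'X_-'w\Big] \tag{7}$$
with $c'>0$, for all but finitely many $\theta$, and hence for all $\theta$ by continuity.

Consider on $\Omega^3$ the function
$$W(y,y_+,y_-)=\left(\frac{g[y,y_+]\,g[y,y_-]}{g'(y)\,g[y_+,y_-]}\right)^{\nu-1}.$$
It equals $1$ when $y=y_+$ and when $y=y_-$. Therefore $W=1+D\Theta$, where $-\Theta$ is the second divided difference of $W$ in its first variable at $y,y_+,y_-$.

The function $\Theta$ is symmetric in $y_+,y_-$. As a function of $(\theta,\phi)$ it is thus even in each variable, and $\|\Theta\|_{C^{n+4}}\le C|u|_\sigma$. So (7) has the asserted form, with
$$a=c'J^{2\nu-1}g'(y)^{\nu-1},\qquad b=g[y_+,y_-]^{\nu-1}\rho^n\sin\psi\,\frac{\sin t}{\sin\phi}X_+'X_-',$$
$$\mathcal Rw=M[D\Theta w]=\frac{c_\nu}{c_{\nu+1}}\sin^2\!\alpha\,\sin^2\!\theta\;M_{\nu+1}[\Theta w].$$
The functions $a,b$ are within $O(|u|_\sigma)$ of positive constants, and (3) bounds $\mathcal R$. All kernels are invariant under $(\theta,\phi)\mapsto(\theta+\pi,\phi+\pi)$. This proves (b).

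For (c), we have $\dot X_\pm=X_\pm'(\zeta_\pm\pm\dot\alpha)$. Hence
$$\dot\psi\,t'-\psi'\dot t=X_+'X_-'(\Delta\zeta+\dot\alpha).$$
By (2), the variation of $h$ is the function $v$ in (4) with $w=\Delta\zeta+\dot\alpha$. The variation of the argument $X$ contributes $\zeta\,\partial_\theta F$. ∎

For $u=u^\varepsilon$ and $\alpha=\alpha_0+\varepsilon$, the kernel in (6) is holomorphic in $(\varepsilon,\theta,\phi)$ on any fixed strips when $\varepsilon$ is small. By (G1), $|\partial_\alpha^jp_k^\mu(\alpha)|\le k^j$. So $M_\mu$ depends smoothly on $\alpha$ as an operator from $\mathcal A_{\sigma_0+3}$ to $\mathcal A_{\sigma_0+2}$. Therefore
$$E^\varepsilon=F(u^\varepsilon,\alpha_0+\varepsilon)-\lambda(\varepsilon)$$
is a smooth curve in $\mathcal A_{\sigma_0+2}$, and Lemma 3 gives
$$\|E^\varepsilon\|_{\sigma_0+2}=O(\varepsilon^7),\qquad\|\partial_\varepsilon E^\varepsilon\|_{\sigma_0+2}=O(\varepsilon^6). \tag{8}$$

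## 5. Choice of the parameter

**Lemma 5.** *There is $c>0$ with the following property. For every $B\ge1$ there are an integer $k_1$ and arbitrarily small $\varepsilon>0$ such that $\alpha=\alpha_0+\varepsilon$ satisfies*
$$|\sin k\alpha|\ge c\varepsilon/k\quad(k\ge1),\qquad |p_k(\alpha)|\ge B\varepsilon k^{-\nu-1}\quad(k\ge k_1). \tag{9}$$

*Proof.* We use nested intervals, in the spirit of Schmidt [Sc]. Constants in this proof do not depend on $B$. Let $\eta\le1/B$ be small. We seek $x=\alpha/\pi$ in the interval $I$ corresponding to $\eta\le\varepsilon\le2\eta$.

By (G2), for $k\ge k_1$ with $k_1$ large, the set where $|p_k(\pi x)|\le2B\eta k^{-\nu-1}$ is covered by intervals of length at most $CB\eta/k^2$. We call them *$k$-gaps*. There is at most one for each fraction
$$r=\frac{4i+n}{4k+2n-4},\qquad i\in\mathbb Z,$$
and it lies within $C/k^2$ of $r$.

*Step 1: small denominators.* Remove from $I$ the $k$-gaps with $k_1\le k\le1/\eta$. For each $k$, only $O(1)$ of them meet $I$. Their total length is $O(B\eta/k_1)$.

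Also remove the $c_1\eta/q$-neighbourhood of each reduced fraction with denominator $q\le1/\eta$. Fractions with $q<2^{i+1}$ are $4^{-i-1}$-separated, so $O(1+4^i\eta)$ of those with $2^i\le q<2^{i+1}$ are relevant. Summing over $i$, we remove $O(1/\eta)$ intervals, of total length $O(c_1\eta)$.

Take $c_1$ small and $k_1=k_1(B)$ large. At least half of $I$ remains, in $O(1/\eta)$ components. So it contains a closed interval $I_0$ of length $c_2\eta^2$, where $c_2\le\min(c_1,1/30)$.

*Step 2: a Cantor set.* Put $Q_j=3^j/\eta$ and $\ell_j=c_2Q_j^{-2}$. We build a binary tree of closed intervals with root $I_0$. Each interval of level $j$ has length $\ell_j$ and is at distance at least $\ell_j$ from all fractions with denominator at most $Q_j$.

To pass to the next level, divide such an interval into nine equal parts. Fractions with denominator at most $Q_{j+1}$ are more than $3\ell_j$ apart. So at most one is within $\ell_j$ of the interval, and it excludes at most three parts. Keep two of the others.

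Every $x$ in the resulting Cantor set $\mathcal C$ satisfies
$$|x-p/q|\ge c\min(\eta/q,\,1/q^2)\quad\text{for all fractions }p/q. \tag{10}$$
This gives the first inequality in (9).

*Step 3: the remaining gaps.* Say that a $k$-gap has *generation* $j\ge1$ if $Q_{j-1}<k\le Q_j$. Let $I'$ be an interval of level $j$. We claim that at most $C_2$ gaps of generation $j$ meet $\mathcal C\cap I'$.

The fraction $r$ of such a gap has denominator $O(Q_j)$ and lies within $O(Q_j^{-2})$ of $\mathcal C\cap I'$. So it takes $O(1)$ values. By (10), its reduced denominator is at least $cQ_j$. That denominator divides $4k+2n-4=O(Q_j)$, so each value of $r$ arises from $O(1)$ values of $k$. This proves the claim.

Fix $N$ with $2^N>2C_2N$. Let $I'$ have level $iN$, where $i\ge1$. At most $C_2N$ gaps of generations $(i-1)N+1,\dots,iN$ meet $\mathcal C\cap I'$. Each has length at most $CB\eta Q_{(i-1)N}^{-2}$, which is less than $\ell_{(i+1)N}$ if $\eta$ is small.

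Each of these gaps therefore meets at most two of the $2^N$ descendants of $I'$ at level $(i+1)N$. Some descendant meets none of them. Repeating this choice gives a point of $\mathcal C$ that lies in no gap. ∎

## 6. Proof of Theorem 1

In this section all functions are $\pi$-periodic, and $\alpha=\alpha_0+\varepsilon$.

**Lemma 6.** *Fix $B$ large enough, and let $\varepsilon$ be sufficiently small and satisfy (9). If $\sigma\in[\sigma_0,\sigma_0+2]$ and $|u-u^\varepsilon|_\sigma\le\varepsilon^2$, then for every $f\in\mathcal A_\sigma^+$ the equation $(M+\mathcal R)w=f$ has a unique solution in $\mathcal A_\sigma$. It satisfies $\|w\|_\sigma\le C\varepsilon^{-1}\|f\|_\sigma^+$.*

*Proof.* We use the equivalent norms given by the basis $(q_k^\nu)$. By Lemma 4, $\mathcal R:\mathcal A_\sigma\to\mathcal A_\sigma^+$ has norm at most $C_1\varepsilon$, with $C_1\ge1$ independent of $B$.

We first compute the matrix entries of $M+\mathcal R$ indexed by $Z$. Take $u=u^\varepsilon$. By (4),
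$$M+\mathcal R=U_\varepsilon\mathcal T_{h_\varepsilon}V_\varepsilon,$$
where $U_\varepsilon,V_\varepsilon$ are weighted composition operators that depend smoothly on $\varepsilon$ and are nonzero scalars at $\varepsilon=0$. By (1),
$$\langle p_k\mathcal T_hv\rangle=\langle p_k\Phi_k'(h)v\rangle.$$

Let $j,k\in Z$. Then $\mathcal T_{s_0}p_j=0$, and the range of $\mathcal T_{s_0}$ is orthogonal to $p_k$. So the derivatives of $U_\varepsilon$ and $V_\varepsilon$ do not contribute at first order, and
$$\langle p_k(M+\mathcal R)p_j\rangle=\varepsilon\,U_0V_0\,\Phi_k''(s_0)\langle f_1p_jp_k\rangle+O_{j,k}(\varepsilon^2).$$
The same holds when $|u-u^\varepsilon|_\sigma\le\varepsilon^2$, since $\mathcal R$ is Lipschitz in $u$.

By Lemma 2, the leading term is a diagonal matrix with entries $\varepsilon d_k$, where $|d_k|\ge c|P_k'(s_0)|$. By (G2), $|d_k|\ge d(1+k)^{-\nu-1}$ for all $k\in Z$, with $d>0$ independent of $B$.

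Let $\Pi$ be the coordinate projection onto the indices $k\in Z$ with $k<k_1$. Let $\mathcal D$ be the diagonal operator with entries $\varepsilon d_k$ at these indices and $p_k(\alpha)$ at the others. For small $\varepsilon$, all the latter entries have absolute value at least $B\varepsilon(1+k)^{-\nu-1}$. This follows from (9) for $k\ge k_1$, and from continuity for $k<k_1$.

Put $\mathcal K=\mathcal D^{-1}(M+\mathcal R-\mathcal D)$, a bounded operator on $\mathcal A_\sigma$. With respect to $\Pi$ and $1-\Pi$, the norms of its blocks are at most
$$\begin{pmatrix}O_{k_1}(\varepsilon)&C_1/d\\ C_1/B&C_1/B\end{pmatrix}.$$
Set $\Gamma=1+4C_1/d$ and $B=4\Gamma C_1$. In the norm $\|\Pi w\|+\Gamma\|(1-\Pi)w\|$, we have $\|\mathcal K\|\le1/2$ for small $\varepsilon$. The equation is equivalent to $(1+\mathcal K)w=\mathcal D^{-1}f$, and the lemma follows. ∎

Fix such an $\varepsilon$. Suppose that $u$ is real, that $\sigma\in[\sigma_0+1,\sigma_0+2]$, and that $|u-u^\varepsilon|_\sigma\le\varepsilon^2$. Lemmas 4 and 6 give
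$$\|\mathcal L_u^{-1}f\|_{\sigma-\delta}\le C\varepsilon^{-1}\delta^{-\nu-1}\|f\|_\sigma\qquad(0<\delta\le1). \tag{11}$$

We also need
$$\big|\overline{\mathcal L_u^{-1}1}\big|\ge c. \tag{12}$$
To prove this, put $\zeta_*=\partial_\varepsilon u^\varepsilon/(1+(u^\varepsilon)')$. Lemma 4(c), (8), and the Lipschitz dependence of $\mathcal L_u$ on $u$ give
$$\mathcal L_u(1+\Delta\zeta_*)=\lambda'(\varepsilon)+O(\varepsilon^2)\quad\text{in }\mathcal A_{\sigma_0+1}.$$
Apply (11) and take means. We get $1=\lambda'(\varepsilon)\,\overline{\mathcal L_u^{-1}1}+O(\varepsilon)$, which proves (12).

**The Newton step.** Given $u$ and a real number $\lambda$, put
$$E=F(u,\alpha)-\lambda,\qquad \beta=\overline{\mathcal L_u^{-1}E}\,\big/\,\overline{\mathcal L_u^{-1}1},\qquad w=\mathcal L_u^{-1}(\beta-E).$$
The function $w$ is even and has mean zero. By the first inequality in (9), we can solve $\Delta\zeta=w$ with $\zeta$ odd. Set
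$$\tilde u=u+X'\zeta,\qquad\tilde\lambda=\lambda+\beta.$$
Both are real. By (9), (11), (12) and Cauchy's estimates, there is $p=p(n)\ge1$ such that
$$|\beta|+|\tilde u-u|_{\sigma-\delta}\le C\varepsilon^{-3}\delta^{-p}\|E\|_\sigma. \tag{13}$$

By Lemma 4(c), the new error is $\zeta E'$ plus the Taylor remainder of $F$. By Lemma 4(a), that remainder is $O(|\tilde u-u|_{\sigma-\delta}^2)$ as long as $|\tilde u|_{\sigma-\delta}\le c_0/2$. Thus
$$\|F(\tilde u,\alpha)-\tilde\lambda\|_{\sigma-\delta}\le C\varepsilon^{-6}\delta^{-2p}\|E\|_\sigma^2. \tag{14}$$

**Convergence.** Start from $(u^\varepsilon,\lambda(\varepsilon))$ with $\sigma=\sigma_0+2$, and use $\delta=2^{-j-1}$ at step $j\ge0$. Let $e_j$ be the norm of the error before step $j$. By (8), $e_0=O(\varepsilon^7)$.

If $e_j\le4^{-pj}e_0$, then (14) gives
$$e_{j+1}\le C4^p\varepsilon^{-6}e_0e_j\le4^{-p}e_j$$
for small $\varepsilon$. By (13), the corrections have total size $O(\varepsilon^4)$. So the condition $|u-u^\varepsilon|_\sigma\le\varepsilon^2$ persists and the induction continues. The iterates converge in $\mathcal U_{\sigma_0+1}$ to a real $u=u^\varepsilon+O(\varepsilon^4)$ for which $F(u,\alpha)$ is constant.

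The body $K(u,\alpha)$ therefore has constant sections. Its gauge is even, $\pi$-periodic and analytic, hence an even analytic function on the sphere. It equals $s_0+\varepsilon f_1+O(\varepsilon^2)$ in every $C^r$ norm. For small $\varepsilon$ the boundary has positive curvature, and the body is not a ball, because it is origin-symmetric and $f_1$ is not constant.

As $\varepsilon\to0$ through the values in Lemma 5, these bodies tend to $s_0^{-1}\mathbb B$. By Lemma 1, the radii $s_0^{-1}$ are dense in $(1,\infty)$. This proves Theorem 1. ∎

## 7. Proof of Theorem 2

The notation of this section is independent of the preceding ones. We find an exact solution of a limiting problem, in which the bodies shrink to the unit disc, and then perturb it.

We use two results of Hamilton [Ha]:

- (Theorem II.3.1.1.) If a smooth tame family of invertible linear maps has a continuous tame family of inverses, then the inverses form a smooth tame family.
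- (Theorem III.1.1.3.) A smooth tame map between tame Fréchet spaces is locally surjective if its derivative has a smooth tame family of right inverses.

Composition and inversion of circle diffeomorphisms are smooth tame, and direct summands of $C^\infty(S^1)$ of the kind used below are tame spaces [Ha, Part II].

### 7.1. The equation

Let $\mathcal X$ be the space of smooth $4$-periodic functions vanishing on $\mathbb Z$, and let
$$\mathcal Y=\Big\{g\in\mathcal X:\int_0^4(-1)^{\lfloor y\rfloor}g(y)\,dy=0\Big\}.$$
Consider diffeomorphisms $T$ of $\mathbb R$ for which $T-\mathrm{id}-1$ lies in $\mathcal X$ and is small in $C^2$.

Let $\alpha=\pi/(8N)$, with $N$ a large integer. The tangents to the unit circle at angles $2\alpha y$ and $2\alpha T(y)$ meet at the point with polar angle $t$ and radius $1/\cos\psi$, where
$$t=\alpha(T(y)+y),\qquad\psi=\alpha(T(y)-y).$$
These points trace a smooth, closed, origin-symmetric curve. For $h(t)=\cos\psi$ we have
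$$h+h''=(1-\psi_t^2)\cos\psi-\psi_{tt}\sin\psi>0,$$
since $\psi_t$ and $\alpha\psi_{tt}$ are small, uniformly in $\alpha$. So the curve bounds a convex body $K_T$ of positive curvature.

The chord of $K_T$ tangent at angle $2\alpha y$ has length $\alpha\ell_T(y)$, where
$$\ell_T(y)=f_\alpha(Ty-y)+f_\alpha(y-T^{-1}y),\qquad f_\alpha(v)=\frac{\tan\alpha v}{\alpha}.$$
This formula is smooth in real $\alpha$ near $0$, with $f_0(v)=v$. We must solve $\ell_T=\ell_S$ with $T\ne S$.

The difference $\ell_T-\ell_S$ always lies in $\mathcal Y$. Indeed, $\ell_T=2f_\alpha(1)$ on $\mathbb Z$. Moreover, $\int_i^{i+1}f_\alpha(Ty-y)(T'-1)\,dy=0$ for $i\in\mathbb Z$, so
$$\int_{i+1}^{i+2}f_\alpha(y-T^{-1}y)\,dy=\int_i^{i+1}f_\alpha(Ty-y)\,dy.$$
The alternating integral of $\ell_T$ therefore vanishes.

Write $T_*g=(g/T')\circ T^{-1}$. The derivative of $\ell_T-\ell_S$ with respect to $(T,S)$ is
$$\Lambda(\omega_1,\omega_2)=(1+T_*)\omega_1+(1+S_*)\omega_2,\qquad\Lambda:\mathcal X^2\to\mathcal Y,$$
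where $\omega_1=f_\alpha'(T-\mathrm{id})\,\dot T$ and $\omega_2=-f_\alpha'(S-\mathrm{id})\,\dot S$.

### 7.2. A solution at $\alpha=0$

Fix a small $\eta>0$ such that $\mu=e^{\eta^2}$ is irrational. Choose smooth functions $d,G$ on $[0,1]$, with $d$ and $G-\mathrm{id}$ of size $O(\eta)$ in $C^2$, as follows.

- The function $d$ is positive on $(0,1)$. It equals $\eta y$ near $0$, $\eta$ on $[\frac14,\frac34]$, and $\eta(1-y)/(1+\eta)$ near $1$.
- The function $G$ is the identity near $0$ and $1$, satisfies $|G-\mathrm{id}|\le\eta/2$, and equals $\frac12+\eta^{-1}\log(1+\eta(y-\frac12))$ on $[\frac14,\frac34]$.

For $i\in\mathbb Z$ and $y\in[0,1]$, put $T(i+y)=i+1+T_i(y)$ and $S(i+y)=i+1+S_i(y)$, where indices are taken modulo $4$ and
$$(T_0,\dots,T_3)=\big(\mathrm{id}+d,\ (\mathrm{id}+d)^{-1},\ G+d,\ (G+d)^{-1}\big),$$
$$(S_0,\dots,S_3)=\big(\mathrm{id},\ \mathrm{id},\ G,\ G^{-1}\big).$$
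Near each integer, $S$ is a translation and $T$ is affine with slope $(1+\eta)^{\pm1}$. So both maps are smooth.

At $\alpha=0$ we have $\ell_T(i+y)=2+T_i(y)-T_{i-1}^{-1}(y)$. For $i=0,1,2,3$, both $\ell_T-2$ and $\ell_S-2$ therefore equal
$$\mathrm{id}-G,\qquad0,\qquad G-\mathrm{id},\qquad0.$$
We call this solution the *base pair*.

We record some of its dynamics. The map $\chi=S^{-1}T$ equals $\mathrm{id}+d$ on $[0,1]$. It fixes each integer and is affine near it, with slope $(1+\eta)^{\pm1}$.

On $[0,1]$ we also have $S^{-2}\chi S^2=G^{-1}\circ(G+d)$. In the coordinate $z=y-\frac12$, this map is $z\mapsto\mu z+(\mu-1)/\eta$ for $|z|\le\frac15$. It follows that there is $y_0=\frac12+O(\eta)$ such that, on $J=(y_0-\frac16,y_0+\frac16)$,

- $\chi$ is translation by $\eta$;
- $\gamma=\chi^{-1}S^{-2}\chi S^2$ is dilation by $\mu$ about $y_0$.

**Lemma 7.** *For the base pair:*

**(a)** *at every point, some word in $T^{\pm1},S^{\pm1}$ has derivative greater than $8$;*

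**(b)** *the range of $\Lambda$ is dense in $\mathcal Y$.*

*Proof.* (a) At an integer, use a power of $\chi$. Any other point can be moved into $[y_0,y_0+\eta]$ by powers of $S$ and $\chi$. Then apply $\gamma$ repeatedly, using $\chi^{-1}$ when needed to return to that interval. Each round multiplies the derivative by $\mu>1$.

(b) Let $\varphi$ be a $4$-periodic distribution that annihilates the range. Away from $\mathbb Z$ we have $\varphi\circ T=\varphi\circ S=-\varphi$. So $\varphi$ is invariant there under $\chi$ and $\gamma$.

On $J$, therefore, $\varphi$ agrees with an $\eta$-periodic distribution. That distribution also has period $\eta/\mu$ on an interval longer than $\eta$, and hence everywhere. It is thus constant. Using $\chi$ and $S$, we get $\varphi=c(-1)^{\lfloor y\rfloor}$ away from $\mathbb Z$.

The difference $\varphi-c(-1)^{\lfloor y\rfloor}$ is a finite combination of Dirac masses and their derivatives at the integers. As a functional on $\mathcal X$ it is invariant under $\chi_*$. But $\chi_*$ multiplies the $j$-th derivative at an integer by $(1+\eta)^{\pm(j+1)}\ne1$. So no derivatives of positive order occur, and $\varphi$ annihilates $\mathcal Y$. The Hahn–Banach theorem gives (b). ∎

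### 7.3. A tame right inverse

**Lemma 8.** *On a neighbourhood of the base pair, $\Lambda$ has a smooth tame family of right inverses.*

*Proof.* By Lemma 7(a), there are a finite smooth partition of unity $(\beta_j)$ on $\mathbb R/4\mathbb Z$ and words $W_j$ with $W_j'>8$ on $\operatorname{supp}\beta_j$. This remains true for nearby pairs. Writing $|W|$ for the length of a word, define
$$Pg=\sum_j(-1)^{|W_j|}(W_j)_*(\beta_jg).$$
Telescoping along each word, and using $1+T_*^{-1}=(1+T_*)T_*^{-1}$ and its analogue for $S$, we obtain
$$1-P=\Lambda V_0$$
for a smooth tame family $V_0:\mathcal Y\to\mathcal X^2$. In particular, $P$ preserves $\mathcal Y$.

For $r\ge2$, use the norms $\|g\|_r=\|g^{(r)}\|_{L^1}$ on $\mathcal Y$. They are tamely equivalent to the $C^r$ norms. Put $m_r=1+\|T-\mathrm{id}\|_{C^{r+1}}+\|S-\mathrm{id}\|_{C^{r+1}}$. We have the following inequality of Lasota–Yorke type [LY]:
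$$\|Pg\|_r\le\tfrac18\|g\|_r+C_rm_r\|g\|_{L^1}. \tag{15}$$

Indeed, after a change of variables, the terms containing $g^{(r)}$ contribute at most
$$\sum_j\int\beta_j|g^{(r)}|(W_j')^{-r}\le8^{-r}\|g\|_r.$$
The terms containing $g^{(i)}$ with $i<r$ contribute at most $C_rm_{r-i}\|g^{(i)}\|_{L^1}$. By interpolation this is at most $C_r\|g\|_r^{i/r}(m_r\|g\|_{L^1})^{1-i/r}$. Young's inequality gives (15).

We next correct $P$ by an operator of finite rank. The space $\mathcal Y$ is defined by five linear conditions that are continuous in the supremum norm. Fix a projection onto $\mathcal Y$ that subtracts a combination of five fixed smooth functions. Let $\Pi$ be a Fejér mean followed by this projection. Given $\delta>0$, a mean of sufficiently high order gives
$$\|g-\Pi g\|_{L^1}\le\delta\|g\|_2,\qquad\|g-\Pi g\|_2\le3\|g\|_2\qquad(g\in\mathcal Y).$$
For small $\delta$, (15) shows that $\|P(1-\Pi)g\|_2\le\frac12\|g\|_2$ near the base pair.

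By Lemma 7(b), there is a fixed operator $V_1:\mathcal Y\to\mathcal X^2$, of finite rank and continuous for $\|\cdot\|_2$, such that
$$\|(P\Pi-\Lambda V_1)g\|_2\le\tfrac18\|g\|_2$$
at the base pair. The same holds nearby with $\frac14$ in place of $\frac18$.

Put $Q=P-\Lambda V_1$. Then $\Lambda(V_0+V_1)=1-Q$, and
$$\|Qg\|_2\le\tfrac34\|g\|_2,\qquad\|Qg\|_r\le\tfrac18\|g\|_r+C_rm_r\|g\|_2.$$
Iterating gives
$$\|Q^jg\|_r\le8^{-j}\|g\|_r+C_r'(3/4)^jm_r\|g\|_2.$$
So $\sum_jQ^j$ converges, locally uniformly in each norm, to a continuous tame inverse of $1-Q$. By Hamilton's first theorem it is smooth tame. The required right inverse is $(V_0+V_1)(1-Q)^{-1}$. ∎

### 7.4. Conclusion

Consider the smooth tame map
$$(\alpha,T,S)\longmapsto(\alpha,\ell_T-\ell_S)\in\mathbb R\times\mathcal Y.$$
Its derivative is block triangular. By Lemma 8 it has a smooth tame family of right inverses for small $\alpha$ and $(T,S)$ near the base pair. By Hamilton's second theorem the map is locally surjective.

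Thus, for all sufficiently small $\alpha$, there is a solution of $\ell_T=\ell_S$ in any prescribed neighbourhood of the base pair. Take $\alpha=\pi/(8N)$ with $N$ large. Then $K_T$ and $K_S$ have equal chords on every tangent to the unit circle.

For the base pair, $\max(T-\mathrm{id})\ge1+\eta$, while $\max(S-\mathrm{id})\le1+\eta/2$. These maxima remain different nearby. So $K_T$ and $K_S$ have different circumradii and are not congruent. This proves Theorem 2. ∎

## References

[BL] J. A. Barker and D. G. Larman, Determination of convex bodies by certain sets of sectional volumes, *Discrete Math.* 241 (2001), 79–96.

[BP] D. Bambusi and S. Paleari, Families of periodic solutions of resonant PDEs, *J. Nonlinear Sci.* 11 (2001), 69–87.

[DLMF] *NIST Digital Library of Mathematical Functions.*

[H] J. Haddad, An approximate counterexample to the Barker–Larman problem in dimension 4, arXiv:2609.10257.

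[Ha] R. S. Hamilton, The inverse function theorem of Nash and Moser, *Bull. Amer. Math. Soc.* 7 (1982), 65–222.

[HR] J. Haddad and D. Ryabogin, On convex bodies with constant non-central sections, arXiv:2605.00299.

[LY] A. Lasota and J. A. Yorke, On the existence of invariant measures for piecewise monotonic transformations, *Trans. Amer. Math. Soc.* 186 (1973), 481–488.

[Sa] L. A. Santaló, Two characteristic properties of circles on a spherical surface (Spanish), *Math. Notae* 11 (1951), 73–78.

[Sc] W. M. Schmidt, On badly approximable numbers and certain games, *Trans. Amer. Math. Soc.* 123 (1966), 178–199.

[Sz] G. Szegő, *Orthogonal Polynomials*, 4th ed., Amer. Math. Soc., 1975.

[Y] V. Yaskin, Unique determination of convex polytopes by non-central sections, *Math. Ann.* 349 (2011), 647–655.

[YY] V. Yaskin and M. Yaskina, Thick sections of convex bodies, *Adv. in Appl. Math.* 71 (2015), 174–189.

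[YZ] V. Yaskin and N. Zhang, Non-central sections of convex bodies, arXiv:1509.08174.

[Z] E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems, I, *Comm. Pure Appl. Math.* 28 (1975), 91–140.
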